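\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\lin}{lin}

\begin{document}

\title[Crepant Resolutions of Gorenstein Toric Singularities]{On the Existence Problem for Crepant Resolutions of Gorenstein Toric Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sets of integers occur as the set of crepantly resolvable members of a polynomial series of Gorenstein toric singularities: they are exactly the sets of the complexity class $\mathsf{NE}$. It follows that in every sufficiently large fixed dimension, and with a bounded number of rays, the existence of a crepant resolution (equivalently, of a unimodular triangulation of a lattice polytope) is $\mathsf{NEXP}$-complete, and that it is undecidable whether a given series has a resolvable member.
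\end{abstract}

\maketitle

\section{Introduction}

\noindent The cone over a $(d-1)$-dimensional lattice polytope $P$ defines a $d$-dimensional Gorenstein toric variety $U_P$, and $U_P$ has a crepant resolution precisely when $P$ has a basic (or ``unimodular'') triangulation. For $d\le 3$ this is always the case. To say when it is the case for $d\ge4$ is the \emph{Existence Problem}. It was posed for quotient singularities by Ito and Reid \cite{IR} and studied systematically in \cite{DHZ2}; see \cite{HPPS} for general $P$. The known answers are of the following kinds.\smallskip

\noindent(i) All toric locally complete intersection singularities have crepant resolutions \cite{DHZ1}, \cite{DHaZ}. Their polytopes are the iterated prisms of Nakajima \cite{Nakajima}, whose parameters also determine the defining equations, by a recursion of Dais and Henk \cite{DH2}.\smallskip

\noindent(ii) For several series depending on integer parameters, the resolvable members are described by congruences or continued fractions \cite{DH1}, \cite{DHH}, \cite{BCJ}.\smallskip

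\noindent(iii) It is necessary that the Hilbert basis of the cone lie in $P$. This is not sufficient \cite{BGS}, \cite{FZ}, but the exceptions have appeared to be sporadic: among the four-dimensional cyclic quotient singularities of order less than $100$ there are only two \cite{Burek}.\smallskip

\noindent(iv) An individual $P$ can be tested by searching through triangulations or height functions \cite{DHZ2}, \cite{Burek}.\smallskip

One may hope that (i)--(iii) are instances of a general arithmetic criterion, at least in fixed dimension. Our Main Theorem (Thm.~\ref{MAIN}) shows that there is no such criterion, and identifies exactly what can happen instead. If the vertices of $P_n$ are polynomials in $n$, then the set of those $n$ for which $U_{P_n}$ has a crepant resolution can be the set of primes, or any other set recognizable in nondeterministic time polynomial in $n$, and it can be nothing else. A single dimension and a single bound on the number of vertices suffice. Hence, without any unproved hypothesis, the Existence Problem has no polynomial-time solution in large fixed dimension (Cor.~\ref{KOR}). The theorem is about arbitrary proper crepant resolutions, and our polytopes are not simplices. The projective case and the case of quotient singularities remain open.

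We know of no earlier lower bound for the Existence Problem in fixed dimension. The closest results are the $\mathsf{NP}$-hardness of finding smallest triangulations of $3$-polytopes with many vertices \cite{BDR}, and the hardness of Presburger sentences with boundedly many variables and inequalities \cite{NP}. The proof uses several known ideas. Santos \cite{Santos} controlled triangulations through the locally acyclic orientations which they induce on prisms; the words of \S 2 are a version of this. Encoding a computation by translation-invariant constraints, with only a few integers as input, goes back to \cite{JS} and \cite{Orlin}; see also \cite{GI}. We also use toric resolution by lattice points of parallelepipeds \cite{KKMS}, one-point suspensions \cite{DRS}, and the triangulation of Nakajima's prisms from \cite{DHaZ}. The new ingredients are the ``relays'' of \S 2, which force arbitrarily long patterns with a bounded number of vertices, and the gluing result Prop.~\ref{GLUE}.\medskip

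\noindent We first fix notation and recall some standard facts in \textsf{(a)}--\textsf{(d)}. Our reference for triangulations is \cite{DRS}.\medskip

\noindent\textsf{(a)} Our lattices $\Lambda$ carry a linear \emph{height} function $\Lambda\to\Z$, and the vertices of a lattice polytope are lattice points of height $1$. We write $\lin$, $\pos$ and $\conv$ for the linear, positive and convex hull, and $\Lambda_Z:=\Lambda\cap\lin(Z)$. A sublattice is \emph{saturated} if it is a direct summand. A set of lattice points, or the simplex which it spans, is \emph{basic} if it is part of a $\Z$-basis of $\Lambda$. A triangulation is basic if all its simplices are. It then uses all lattice points, and it induces a basic triangulation on every face. We let $U_P$ be the affine toric variety of the cone $\pos(P)$ with respect to $\Lambda_P$.\medskip

\noindent\textsf{(b)} A \emph{crepant resolution} of $U_P$ is a proper birational morphism $f:Y\to U_P$ with $Y$ smooth and $K_Y=f^*K_{U_P}$. The toric ones correspond to the basic triangulations of $P$, and there are no others. Indeed, a triangulation using all lattice points of $P$ gives a crepant toric model with terminal singularities, which is isomorphic to $Y$ in codimension one. So the vector fields of the torus are regular on $Y$. They are complete because $f$ is proper. Hence the rational torus action on $Y$ is holomorphic, therefore regular, and $Y$ is toric.\medskip

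\noindent\textsf{(c)} Let $G$ have a basic triangulation, and let $p\in\Lambda_G$ be a point of height $1$ outside $G$. \emph{Placing} $p$ means adding the cones with apex $p$ over the boundary simplices visible from $p$. Each facet of $G$ is cut out by a linear form $\xi\le0$ on $G$ with $\xi(\Lambda_G)=\Z$. If $\xi(p)\le1$ for all these forms, then the resulting triangulation of $\conv(G\cup\{p\})$ is basic. Placing commutes with restriction to faces.\medskip

\noindent\textsf{(d)} A set $L$ of positive integers belongs to $\mathsf{NE}$ if some nondeterministic Turing machine recognizes $n\in L$ in time polynomial in $n$ (that is, in time $2^{O(s)}$, where $s$ is the number of digits of $n$). The class $\mathsf{NEXP}$ allows time $2^{s^{O(1)}}$. By padding, $\mathsf{NE}$ contains $\mathsf{NEXP}$-complete sets, and $\mathsf{NP}\ne\mathsf{NEXP}$ by the nondeterministic time hierarchy theorem \cite{AB}. The \emph{spectrum} of a first-order sentence is the set of cardinalities of its finite models. By a theorem of Jones and Selman \cite{JS}, the spectra are exactly the sets in $\mathsf{NE}$.

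\section{Clock Polytopes and Relays}

\noindent\textsf{(a)} The building blocks of our construction are convex hulls of long parallel segments and of short transversal ones. Fix a lattice $\Z^2=\Z b_1\oplus\Z b_2$ of height $0$. Its vectors are called \emph{vertical}. Put $e:=b_1-b_2$.

\begin{definition}[Clock systems]\label{CLOCKS}
The \emph{shape} of a clock system consists of a finite set $I$ of \emph{clocks}, a finite set $B$ of \emph{bars}, and two distinct \emph{ends} $i(\beta),j(\beta)\in I$ for each bar $\beta$. Its \emph{parameters} are integers $N_i\ge1$, the \emph{lengths} of the clocks, and vectors $g_\beta\in\Z^2$.

Let $\Lambda_0$ be the free abelian group on generators $q_i$ $(i\in I)$ and $z_\beta$ $(\beta\in B)$ of height $1$. Let $\Lambda:=\Lambda_0\oplus\Z^2$, with projection $\pi$ onto $\Lambda_0$. We identify the clock $i$ and the bar $\beta$ with the segments
\[
[\,q_i,\ q_i+N_ie\,]\quad\text{and}\quad[\,z_\beta,\ z_\beta+u_\beta\,],
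\qquad\text{where }\ u_\beta:=q_{j(\beta)}-q_{i(\beta)}+g_\beta .
\]
If $J\subseteq I$, and $B'$ is a set of bars with both ends in $J$, then $G(J,B')$ denotes the convex hull of the clocks in $J$ and the bars in $B'$. We abbreviate $G(J,\varnothing)$ to $G(J)$.
\end{definition}

Let $A_0\subset\Lambda_0$ be the set of projections of the endpoints of all clocks and bars, and $C_0:=\pos(A_0)$. Both depend only on the shape.

\begin{lemma}\label{TU}
\emph{(i)} Every subset of $A_0$ generates a saturated sublattice.

\noindent\emph{(ii)} Every point of $A_0$ spans a ray of $C_0$. The points of $A_0$ which come from $G(J,B')$ are exactly the points of $A_0$ in some face of $C_0$.

\noindent\emph{(iii)} Every lattice point of $G(J,B')$ lies on a clock or is an endpoint of a bar.

\noindent\emph{(iv)} Let $G$ be the convex hull of some of these lattice points, and let the form $\xi$ cut out a facet of $G$. If $\xi$ does not vanish on $\Lambda_G\cap\Z^2$, then $\xi(\Lambda_G)=\xi(\Lambda_G\cap\Z^2)$.
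\end{lemma}

\noindent\textit{Proof}. (i) In the basis consisting of the $q_i$ and the $z_\beta-q_{i(\beta)}$, the points of $A_0$ are unit vectors and the columns of the incidence matrix of a bipartite graph. This matrix is totally unimodular.

(ii) The polytope $\conv(A_0)$ is the Cayley polytope of a simplex and some segments, so all points of $A_0$ are vertices. For the second claim use the form which is $0$ on the $q_i$ with $i\in J$ and the $z_\beta$ with $\beta\in B'$, is $1$ on the other $q_i$, and is $2$ on the other $z_\beta$.

(iii) The $z_\beta$-coordinates of a lattice point are non-negative integers with sum at most $1$. If one of them is $1$, the point lies on that bar, and $u_\beta$ is primitive. Otherwise it lies in $G(J)$, and we argue in the same way with the $q_i$-coordinates.

(iv) The span of the facet projects onto $\lin\pi(G)$. By (i) the projections of its vertices generate $\pi(\Lambda_G)$.\hfill$\square$\medskip

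A \emph{word} on $J$ is a sequence in which each $i\in J$ occurs $N_i$ times. The $k$-th occurrence of $i$ is the \emph{tick} $i_k$, and $i_k<j_l$ means that $i_k$ comes before $j_l$. An initial segment of the word in which each $i$ occurs $h_i$ times determines the \emph{state} $\{q_i+h_ie\mid i\in J\}$.

\begin{lemma}\label{WORDS}
The basic triangulations of $G(J)$ correspond bijectively to the words on $J$. The maximal simplices are spanned by two consecutive states, and restriction to a face $G(J')$ corresponds to deleting the letters outside $J'$.
\end{lemma}

\noindent\textit{Proof}. A maximal basic simplex has two consecutive vertices on one clock, and one vertex on each other clock. So it projects onto the whole simplex $\pi(G(J))$. The simplices of a triangulation are therefore stacked on each other in direction $e$, and each of them advances one clock by one step. The converse and the last claim are clear.\hfill$\square$\medskip

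\noindent\textsf{(b)} The following gadget forces the ticks of a short clock to alternate with a prescribed run of ticks of a long one.

\begin{definition}[Relays]\label{RELAY}
Let $a$ and $c$ be clocks of lengths $\ell\ge 1$ and $N$, and let $\alpha\ge1$ be an integer with $\alpha+\ell\le N-1$. A \emph{relay from $a$ to $c$ at position $\alpha$} consists of a new clock $s$ of length $N$ and four new bars, numbered $1,\dots,4$. To define them, put
\[
s[2k]:=q_s+ke,\qquad c[2k+1]:=q_c+ke,\qquad a[2\alpha+2k]:=q_a+ke\qquad(k\in\Z),
\]
and call the number in brackets the \emph{level}. The clock $s$ occupies the even levels from $0$ to $2N$, the clock $c$ the odd levels from $1$ to $2N+1$, and the clock $a$ the even levels from $\lambda:=2\alpha$ to $\lambda':=2\alpha+2\ell$. Thus $2\le\lambda<\lambda'\le 2N-2$. Let $\delta:=\lambda'-\lambda+3\ge5$. The bars have the vectors
\begin{align*}
u_1&:=s[t]-c[t+1]-b_2, & u_2&:=a[t]-s[t],\\
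u_3&:=c[t+1]-a[t]-b_1, & u_4&:=c[t+\delta+2]-s[t],
\end{align*}
which do not depend on the even integer $t$. Explicitly, $g_1=-b_2$, $g_2=-\alpha e$, $g_3=\alpha e-b_1$ and $g_4=(\ell+2)e$. The two \emph{polytopes of the relay} are
\[
R:=G(\{a,c,s\},\{1,2,3\})\qquad\text{and}\qquad D:=G(\{c,s\},\{4\}).
\]
\end{definition}

\begin{proposition}\label{FORCE}
If basic triangulations of $R$ and $D$ agree on $G(\{c,s\})$, then the induced word on $\{a,c\}$ is the one with
\begin{equation}\label{SYNC}
c_{\alpha+k-1}<a_k<c_{\alpha+k}\qquad\text{for }1\le k\le\ell .
\end{equation}
\end{proposition}

\noindent\textit{Proof}. Define $\rho:\Lambda_R\to\Z^2$ by
\[
\rho(i[t])=(1,t),\qquad\rho(b_1)=-\rho(b_2)=(0,1),\qquad\rho(z_\beta)=0 .
\]
It annihilates $u_1,u_2,u_3$. Let $\Phi$ be the set of the six endpoints of the bars of $R$. Since $u_1+u_2+u_3=-b_1-b_2$, the set $\Phi\cup\{q_c,b_1\}$ is a basis of $\Lambda_R$. Hence $\Phi$ is a basis of $\ker\rho$, it spans a face of $R$, and
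\begin{equation}\label{BASIS}
\Phi\cup\{p,p'\}\text{ is a basis of }\Lambda_R\iff\text{the levels of $p$ and $p'$ differ by }1
\end{equation}
for lattice points $p,p'$ on the clocks. By Lemma \ref{TU}(iii), $\Phi$ spans a simplex of the triangulation. Its link is mapped by $\rho$ onto a subdivision of $\{1\}\times[0,2N+1]$. So the link is a path which visits exactly one point on each level $0,1,\dots,2N+1$, in this order. On odd levels it lies on $c$, and on even levels outside $[\lambda,\lambda']$ it lies on $s$.

The same argument applies to $D$, with the map sending both endpoints of bar $4$ to $0$, and both $s[t]$ and $c[t+\delta+2]$ to $(1,t/2)$. The resulting path starts on $c$ and ends on $s$. At a step from $c$ to $s$ it uses an edge $[s[t],c[t+\delta]]$.

We claim that $t=\lambda-2$. If $t\le\lambda-4$, this edge crosses the edge $[s[t+2],c[t+3]]$ of the first path. If $t\ge\lambda$, then $t+\delta-1\ge\lambda'+2$, and it crosses the edge $[s[t+\delta-1],c[t+\delta-2]]$ of the first path. Both are impossible, as the two triangulations agree on the quadrilateral $G(\{c,s\})$.

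Thus $[s[\lambda-2],c[\lambda'+1]]$ is an edge. It crosses $[s[t],c[t-1]]$ for every even $t\in[\lambda,\lambda']$, so on these levels the first path lies on $a$. Therefore $a[t]$ is joined to both $c[t-1]$ and $c[t+1]$ for all these $t$. By Lemma \ref{WORDS} this says that, for $0\le k\le\ell$, the tick $c_{\alpha+k}$ is preceded by exactly $k$ ticks of $a$.\hfill$\square$\medskip

\noindent\textsf{(c)} To triangulate $R$ we need to know its supporting hyperplanes, and those of certain smaller polytopes.

\begin{lemma}\label{FACES}
Let $G$ be the convex hull of the bars $1,2,3$ and of a non-empty interval of lattice points on each of the clocks $a,c,s$. Let $\xi\le0$ on $G$ be a linear form with
\[
\xi(b_1)=\theta-x,\qquad\xi(b_2)=-\theta-x,\qquad\text{where }\theta=\pm1,\ x\in\R .
\]
Suppose that the span of $Z:=G\cap\ker\xi$ contains a non-zero vertical vector. Put $E_i:=\max\{\theta t\mid i[t]\in G\}$. Call a clock \emph{tight} if it meets $Z$, and a bar tight if it lies in $Z$. Then one of the following holds.

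\noindent\emph{(A)} $x=0$, and $E_i=\max\{E_a,E_c,E_s\}$ for every tight clock $i$.

\noindent\emph{(B)} The clock $c$ is tight and is joined by a chain of tight bars to a tight clock $j\in\{a,s\}$, and $x=\pm(E_c-E_j)$ is odd.

\noindent\emph{(C)} The clock $c$ is not tight, $x=(E_s-E_a)/2$, and $2E_c<E_a+E_s$.

\noindent In all cases $x$ is an integer.
\end{lemma}

\noindent\textit{Proof}. Since $\xi(e)=2\theta$, we can write $\xi(i[t])=y_i+\theta t$. Then $y_i\le-E_i$, with equality exactly for the tight clocks. If bar $1$, $2$ or $3$ is tight, then, respectively,
\begin{equation}\label{BARS}
y_s=y_c-x,\qquad y_a=y_s,\qquad y_a=y_c+x .
\end{equation}
If all three bars are tight, then $x=0$ and the $y_i$ coincide, which gives (A). If $c$ is tight and is joined to another tight clock by tight bars, we get (B), because $E_c$ is odd while $E_a$ and $E_s$ are even. If $a$, $s$ and the bars $1$, $3$ are tight but $c$ is not, then $2x=y_a-y_s$ and $2y_c=y_a+y_s$, which gives (C).

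In every other case the tight bars form a forest on $\{a,c,s\}$. Each of its components contains at most one tight clock, or else its tight clocks are $a$ and $s$, joined by bar $2$. Then the equations of the tight clocks and bars can be solved for the $y_i$ for \emph{every} value of $x$. Adjusting the values on the $z_\beta$, we obtain for every $x$ a form vanishing on $Z$ and taking the values $\theta-x$, $-\theta-x$ on $b_1,b_2$. No non-zero vertical vector is annihilated by all these forms. This contradicts the hypothesis.\hfill$\square$

\begin{proposition}\label{EXIST}
The polytopes $R$ and $D$ have basic triangulations which agree on $G(\{c,s\})$.
\end{proposition}

\noindent\textit{Proof}. We build $R$ by placing. By (\ref{BASIS}), the set $\Phi\cup\{s[\lambda-2],c[\lambda-1]\}$ spans a basic simplex. We have
\[
a[\lambda]=2c[\lambda-1]-s[\lambda-2]+u_1-u_3 .
\]
All negative coefficients of $a[\lambda]$ with respect to the vertices of this simplex equal $-1$, so placing $a[\lambda]$ gives a basic triangulation.

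Let $G$ be a polytope as in Lemma \ref{FACES}, with a basic triangulation, and let $\theta=\pm1$. A \emph{step} of the clock $i$ in direction $\theta$ places the point $p=p_0+\theta e$, where $p_0$ is the last point of $i$ in $G$ in this direction. We claim that the triangulation stays basic if
\begin{equation}\label{RULE}
i=c\ \text{ and }\ E_c<\max\{E_a,E_s\},\qquad\text{or}\qquad i\ne c\ \text{ and }\ E_c>\max\{E_a,E_s\}.
\end{equation}
Let $\xi\le 0$ cut out a facet visible from $p$. Then $\theta\xi(e)>0$, and we scale $\xi$ so that $\xi(e)=2\theta$. Now $\xi(p)=\xi(p_0)+2$. Lemma \ref{FACES} applies, since a hyperplane meets the vertical plane in at least a line, and $\xi(\Lambda_R)=\xi(\Z^2)$ by Lemma \ref{TU}(iv). If $x$ is odd, then $\xi(\Lambda_R)=2\Z$ and $\xi(p)\le2$. If $x$ is even, then $\xi(\Lambda_R)=\Z$ and we are in case (A) or (C). By (\ref{RULE}) the clock $i$ is then not tight, so $\xi(p)\le1$. In both cases the claim follows from \S1\textsf{(c)}.

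The top levels of $s,c,a$ are now $\lambda-2,\lambda-1,\lambda$. We make the following steps, all of which obey (\ref{RULE}).
\begin{itemize}
\item Raise $c$ and $a$ alternately, starting with $c$, until $a$ is on level $\lambda'$ and $c$ on level $\lambda'+1$.
\item Raise $s$ from level $\lambda-2$ to level $\lambda'+2$.
\item Raise $c$ and $s$ alternately to the levels $2N+1$ and $2N$.
\item Extend $c$ and $s$ downwards alternately, starting with $c$, to the levels $1$ and $0$.
\end{itemize}
This yields a basic triangulation of $R$. Its word $w$ on $\{c,s\}$ has the state $\{s[\lambda-2],c[\lambda'+1]\}$.

This state and the endpoints of bar $4$ form a basis of $\Lambda_D$, as the map in the proof of Prop.~\ref{FORCE} shows. Starting from this simplex, extend the clocks $c$ and $s$ upwards and downwards in the order prescribed by $w$. A visible facet has $\xi(e)\ne0$, and $\Lambda_D\cap\Z^2=\Z e$. By Lemma \ref{TU}(iv) its primitive form has $\xi(e)=\pm1$, so $\xi(p)\le1$ at every step. We obtain a basic triangulation of $D$ which induces $w$.\hfill$\square$\medskip

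\noindent\textsf{(d)} The last property of these polytopes that we need will let us glue them together.

\begin{definition}\label{TAME}
A lattice polytope $G$ in $\Lambda\otimes\R$ is \emph{tame} if the following holds for $k=1,2$. Whenever a linear form $\xi$ on $\Lambda\otimes\R$ satisfies $\xi\le0$ on $G$ and $\xi(b_k)>0$, and $\lin(G\cap\ker\xi)$ contains a non-zero vertical vector, we have $\xi(\Z^2)=\Z\,\xi(b_k)$.
\end{definition}

\begin{lemma}\label{ISTAME}
The polytopes $G(J)$, $D$ and $R$ are tame.
\end{lemma}

\noindent\textit{Proof}. If $\xi(e)=0$, then $\xi(b_1)=\xi(b_2)$ and there is nothing to prove. This covers $G(J)$ and $D$, whose only vertical directions are multiples of $e$. For $R$ we may assume $\xi(e)=2\theta=\pm2$ and use Lemma \ref{FACES}. Here $(E_a,E_c,E_s)$ is $(\lambda',2N+1,2N)$ or $(-\lambda,-1,0)$. In both cases
\[
|E_c-E_s|=1,\qquad E_a<E_c,\qquad E_a<E_s,\qquad 2E_c\ge E_a+E_s .
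\]
So (C) does not occur. In case (A), and in case (B) with $j=s$, we have $x\in\{0,\pm1\}$. Then $(\xi(b_1),\xi(b_2))$ is one of $\pm(1,-1)$, $\pm(2,0)$, $\pm(0,2)$, and the condition holds. In case (B) with $j=a$, bar $2$ is not tight, since otherwise $y_s=-E_a>-E_s$. So bar $3$ is tight, and $x=E_c-E_a\ge1$ by (\ref{BARS}). Then $\xi(b_1)\le0$ and $\xi(b_2)\le0$, and the condition is vacuous.\hfill$\square$

\section{Series of Gorenstein Toric Singularities}

\noindent A \emph{polynomial series} of dimension $d$ with $v$ generators is a sequence of $(d-1)$-dimensional lattice polytopes
\[
P_n=\conv\{p_1(n),\dots,p_v(n)\}\subset\{1\}\times\R^{d-1},\qquad n=1,2,3,\dots,
\]
where the coordinates of $p_1,\dots,p_v$ are polynomials in $n$ with integer coefficients. Its \emph{resolvable set} is
\[
\mathrm{Res}(P_\bullet):=\{\,n\mid U_{P_n}\text{ has a crepant resolution}\,\}.
\]

\begin{theorem}[Main Theorem]\label{MAIN}
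There are absolute constants $d_0$ and $v_0$ such that the following conditions on a set $L$ of positive integers are equivalent.\smallskip

\noindent\emph{(i)} $L=\mathrm{Res}(P_\bullet)$ for some polynomial series.

\noindent\emph{(ii)} $L=\mathrm{Res}(P_\bullet)$ for a polynomial series of dimension $d_0$ with $v_0$ generators, all of whose members are covered by basic simplices of full dimension.

\noindent\emph{(iii)} $L\in\mathsf{NE}$.

\noindent\emph{(iv)} $L$ is the spectrum of a first-order sentence.
\end{theorem}

\begin{corollary}\label{KOR}
\emph{(i)} Fix $d\ge d_0$. It is $\mathsf{NEXP}$-complete to decide, for a $(d-1)$-dimensional lattice polytope $P$ given by its vertices in binary, whether $U_P$ has a crepant resolution. This remains true for polytopes which have a bounded number of vertices and are covered by basic simplices of full dimension. In particular, the problem lies neither in $\mathsf{NP}$ nor in $\mathsf{coNP}$, and it has no polynomial-time algorithm.

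\noindent\emph{(ii)} No algorithm decides whether a given polynomial series of dimension $d_0$ has a resolvable member, and none decides whether all its members are resolvable.
\end{corollary}

\begin{remark}
(i) A cover by basic simplices implies that the Hilbert basis of $\pos(P)$ lies in $P$. So all members of the series in Thm.~\ref{MAIN}(ii) satisfy the necessary condition (iii) of the Introduction.

\noindent(ii) That condition itself behaves quite differently. For large $n$, the facets of $\pos(P_n)$ are given by fixed polynomials in $n$. The statement that every non-zero lattice point of the cone is the sum of a lattice point of $P_n$ and a point of the cone is then a sentence of parametric Presburger arithmetic. By \cite[Thm.~1.15]{BGW}, it holds for an eventually periodic set of $n$.

\noindent(iii) The constants $d_0$ and $v_0$ can be computed from a universal Turing machine. They are very large, and we make no attempt to estimate them.
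\end{remark}

\begin{examples}
(i) There is a polynomial series such that $U_{P_n}$ has a crepant resolution if and only if $n$ is prime. The same holds for the squares, the powers of $2$, and the Fibonacci numbers.

\noindent(ii) There is a series such that $U_{P_n}$ has a crepant resolution if and only if $2n+2$ is a sum of two primes. All its members are resolvable if and only if Goldbach's conjecture is true.
\end{examples}

\section{Proof of the Main Theorem}

\noindent The substance of Theorem \ref{MAIN} is the implication (iii)$\Rightarrow$(ii), which we prove in three steps. We express a computation by a Boolean formula of fixed shape, translate the formula into a compatibility problem for polytopes $G(J,B')$, and make these polytopes into faces of a single one.\medskip

\noindent$\blacktriangleright$ \textbf{Step 1: From machines to formulas.} A \emph{window formula} of size $N$ has finitely many \emph{arrays} $Y=(Y(1),\dots,Y(N))$ of unknowns in $\{0,1\}$, and finitely many \emph{clauses}. A clause consists of a \emph{length} $\ell\ge1$ and \emph{literals} $(Y_j,\alpha_j,\varepsilon_j)$, $1\le j\le r$. Here $Y_j$ is an array, $\varepsilon_j\in\{0,1\}$, and the \emph{offset} $\alpha_j$ satisfies $1\le\alpha_j\le N-2-\ell$. The clause is satisfied if
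\[
\text{for every }k\in\{1,\dots,\ell\}\text{ there is a $j$ with }Y_j(\alpha_j+k)=\varepsilon_j .
\]
The \emph{parameters} of the formula are $N$, the lengths and the offsets. The remaining data form its \emph{shape}. The formula is \emph{reduced} if each clause has at least two literals and involves no array twice.

\begin{lemma}\label{MACHINE}
There is a fixed shape with the following property. For each $L\in\mathsf{NE}$ there are reduced window formulas $\mathcal F_n$ of this shape, whose parameters are integer polynomials in $n$, such that $\mathcal F_n$ is satisfiable if and only if $n\in L$.
\end{lemma}

\noindent\textit{Proof}. Fix a deterministic one-tape machine $V$ as follows. It starts on the first cell, which holds an end marker, and never moves to the left of this cell. The marker is followed by $m$ ones and then by an arbitrary infinite string $\omega$ in two further letters. The machine writes $m=(n+\kappa)^2+\kappa$, halting without acceptance if this is impossible with $n,\kappa\ge1$. It then simulates the $\kappa$-th nondeterministic machine on the input $n$, taking the choices from $\omega$. If that machine accepts, $V$ returns to the marker and stays there forever in an accepting state. The simulation has polynomial overhead. So for $L\in\mathsf{NE}$ there are a constant $\kappa$ and a polynomial $T(n)\ge1$ with integer coefficients such that, for $m=(n+\kappa)^2+\kappa$, we have $n\in L$ if and only if $V$ is in its accepting state at time $T=T(n)$ for some $\omega$.

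Put $W:=m+T+3$. Up to time $T$ the head does not reach cell $W-1$. For $0\le t\le T$ and $1\le j\le W$, let $\gamma_{tW+j}$ be the content of cell $j$ at time $t$, together with the state if the head is there. Let $\gamma_0$ be a fixed letter. These symbols belong to a fixed finite set $\Gamma$, and there is a fixed function $\phi:\Gamma^3\to\Gamma$ with
\[
\gamma_{k+W}=\phi(\gamma_{k-1},\gamma_k,\gamma_{k+1})\qquad\text{for }1\le k\le TW .
\]
This also holds at the ends of the rows, because the head never visits cell $W$ and never moves left from cell $1$.

Let $N:=(T+1)W+4$, and take one array $Y_\gamma$ for each $\gamma\in\Gamma$. Say that $k$ is \emph{marked} $\gamma$ if $Y_\gamma(k+2)=1$. We impose the following clauses.
\begin{itemize}
\item The indices $0$, $1$ and $2,\dots,m+1$ are marked with their prescribed symbols. Each of $m+2,\dots,W$ is marked with one of the two letters of $\omega$.
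\item For each $(\gamma,\gamma',\gamma'')\in\Gamma^3$ and $1\le k\le TW$: if $k-1,k,k+1$ are marked $\gamma,\gamma',\gamma''$, then $k+W$ is marked $\phi(\gamma,\gamma',\gamma'')$.
\item The index $TW+1$ is not marked with any symbol other than the marker with the accepting state.
\end{itemize}
Their number is fixed, and their parameters are integer polynomials in $m$ and $T$. An accepting run gives a solution. Conversely, given a solution, choose $\omega$ according to the marks of $m+2,\dots,W$. By induction every $k$ is marked with the true symbol $\gamma_k$ of this run, so the run is accepting.

To make the formula reduced, first repeat the literal in each clause which has only one. Then replace each literal $(Y,\alpha,\varepsilon)$ by $(Y',1,\varepsilon)$, with a new array $Y'$. Add the two clauses, of the same length, with literals $(Y,\alpha,0),(Y',1,1)$ and $(Y,\alpha,1),(Y',1,0)$.\hfill$\square$\medskip

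\noindent$\blacktriangleright$ \textbf{Step 2: From formulas to clock systems.} To a reduced window formula we attach a clock system and a list of polytopes $G(J,B')$, called its \emph{pieces}.

For each array $Y$ we take two clocks $Y^0,Y^1$ of length $N$, and the piece $G(\{Y^0,Y^1\})$.

For each clause, of length $\ell$ and with $r$ literals, we take new clocks $x_1,\dots,x_r$ of length $\ell$, and the piece $G(\{x_1,\dots,x_r\})$. Put $x_{r+1}:=x_1$. For the $j$-th literal write $p_j:=Y_j^{1-\varepsilon_j}$ and $p'_j:=Y_j^{\varepsilon_j}$. We add the piece $G(\{x_j,p_j,p'_j,x_{j+1}\})$ and two relays, each with its two polytopes as pieces:
\[
\text{from $x_j$ to $p_j$ at position }\alpha_j,\qquad\text{and from $x_{j+1}$ to $p'_j$ at position }\alpha_j+1 .
\]
The shape of the system and the list of pieces depend only on the shape of the formula. The parameters of the system are integral affine functions of those of the formula. The vertical coordinates of all endpoints of clocks and bars have absolute value at most $N$.

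Triangulations of the pieces are \emph{compatible} if any two of them agree on the intersection of the two pieces, which is a common face.

\begin{proposition}\label{SAT}
The pieces have compatible basic triangulations if and only if the formula is satisfiable.
\end{proposition}

\noindent\textit{Proof}. Given compatible basic triangulations, define $Y(k)=\varepsilon$ if the $k$-th tick of $Y^\varepsilon$ precedes the $k$-th tick of $Y^{1-\varepsilon}$. Suppose that a clause fails at the index $k$. By Prop.~\ref{FORCE}, the word on $\{x_j,p_j,p'_j,x_{j+1}\}$ then satisfies
\[
(x_j)_k<(p_j)_{\alpha_j+k}<(p'_j)_{\alpha_j+k}<(x_{j+1})_k
\]
for every $j$. So in the word on $\{x_1,\dots,x_r\}$ we have $(x_1)_k<\dots<(x_r)_k<(x_1)_k$, which is absurd.

Conversely, let a solution be given. The word on $\{Y^0,Y^1\}$ consists of $N$ consecutive blocks. The $k$-th block contains the two $k$-th ticks, in the order which encodes $Y(k)$. For a clause and an index $k$, choose a literal $j_0$ which is true at $k$. In the $k$-th block of the word on $\{x_1,\dots,x_r\}$, order the clocks cyclically, starting with $x_{j_0+1}$ and ending with $x_{j_0}$. Then $x_j$ comes before $x_{j+1}$ whenever the $j$-th literal is false at $k$.

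The word on $\{x_j,p_j,p'_j,x_{j+1}\}$ arises from the word on $\{p_j,p'_j\}$ by inserting the $k$-th ticks of $x_j$ and $x_{j+1}$ into block $\alpha_j+k$. If the literal is false at $k$, this block becomes $x_j\,p_j\,p'_j\,x_{j+1}$. If it is true, the block starts with $p'_j$, ends with $p_j$, and has $x_j$ and $x_{j+1}$ in between, in the order already chosen. In both cases $x_j$ comes before $p_j$, and $x_{j+1}$ after $p'_j$. So (\ref{SYNC}) holds for both relays.

We triangulate the polytopes of each relay by Prop.~\ref{EXIST}. They then agree with each other and, by Prop.~\ref{FORCE}, induce the word (\ref{SYNC}). Since the formula is reduced, any two other pieces have in common at most one clock, or a pair $\{Y^0,Y^1\}$, $\{x_j,x_{j+1}\}$, $\{x_j,p_j\}$ or $\{x_{j+1},p'_j\}$. On each such pair the words agree by construction.\hfill$\square$\medskip

\noindent$\blacktriangleright$ \textbf{Step 3: Gluing the pieces.} The convex hull of all pieces has many unwanted faces. We remove them by adding auxiliary points, first after projection by $\pi$.

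Let $\mathcal K$ be the set of the cones $\pos\pi(G)$, with $G$ a piece, and of all their faces. By Lemma \ref{TU}(ii) it is a subfan of the fan of faces of $C_0$, and it contains all rays of $C_0$.

\begin{lemma}\label{SEP}
There are a lattice $\Lambda_1$ containing $\Lambda_0$ as a saturated sublattice, with an extension of the height function, a finite set $O\subset\Lambda_1$ of points of height $1$, a subdivision $\Sigma$ of $C_1:=\pos(A_0\cup O)$, and a function $\psi:A_0\cup O\to\Z_{\ge0}$ vanishing exactly on $A_0$, with the following properties.

\noindent\emph{(i)} Every $F\in\mathcal K$ is a face of $C_1$ and contains no point of $O$.

\noindent\emph{(ii)} Every maximal cone $\sigma\in\Sigma$ equals $F+\pos(O_\sigma)$ for some $F\in\mathcal K$ and $O_\sigma\subseteq O$, and $\Lambda_1=(\Lambda_1)_F\oplus\bigoplus_{o\in O_\sigma}\Z o$.

\noindent\emph{(iii)} For each such $\sigma$ there is a linear form which equals $\psi$ on $(A_0\cap F)\cup O_\sigma$ and is larger than $\psi$ on the rest of $A_0\cup O$.
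\end{lemma}

\noindent\textit{Proof}. We first achieve (i)--(iii) inside $\Lambda_0$, ignoring the heights. We start with $\psi=0$ and use only star subdivisions at primitive points $w$ outside the cones of $\mathcal K$. Each of them preserves (i). It also preserves (iii), if we let $\psi(w)$ be slightly larger than the value at $w$ of the piecewise linear function defined so far. Rational values of $\psi$ are scaled to integers at the end.

Subdivide the faces of $C_0$ outside $\mathcal K$ at interior points, in order of decreasing dimension. Afterwards every maximal cone has the form
\[
\tau=F+\pos(w_1,\dots,w_r),\qquad F\in\mathcal K,
\]
with new primitive generators $w_i$ which are linearly independent modulo $\lin(F)$. Let $\mu(\tau)$ be the index of $(\Lambda_0)_F+\sum\Z w_i$ in $\Lambda_0$. If $\mu(\tau)>1$, there is a primitive lattice point $w=y+\sum t_iw_i$ with $y\in F$ and $0\le t_i<1$, not all $t_i$ being zero. We subdivide at $w$. A maximal cone which contains $w$ is replaced by cones of the same form. In each of them, either some $w_i$ has been exchanged for $w$, which multiplies $\mu$ by $t_i<1$, or the part in $\mathcal K$ has been replaced by one of its facets. Thus the pairs $(\dim F,\mu)$ decrease lexicographically. The process therefore stops, and then (ii) holds.

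Now we correct the heights, one new generator at a time. Let $C$ be the current cone, and let the generator $w$ have height $h\ge2$. Adjoin to the lattice new generators $o_1,\dots,o_h$ of height $1$, subject to the single relation $o_1+\dots+o_h=w$. Replace $w$ by these points, and put $\psi(o_j):=\psi(w)/h$. Replace a maximal cone $\tau'+\R_{\ge0}w$ having $w$ as a generator by $\tau'+\pos(o_1,\dots,o_h)$. Replace every other maximal cone $\tau$ by the $h$ cones $\tau+\pos(o_i\mid i\ne j)$, $1\le j\le h$.

The new cones have the form required in (ii). They cover the enlarged cone, because each of its points can be written as $y+\sum t_jo_j$ with $y\in C$ and $\min t_j=0$. To check (iii), extend the linear form $\psi_\tau$ of the old cone by the value $\psi(w)/h$ on those $o_i$ which belong to the new cone. On an omitted $o_j$ it takes the value $\psi_\tau(w)-(h-1)\psi(w)/h$, which is larger than $\psi(w)/h$. So the new cones are the maximal cones of the regular subdivision defined by $\psi$. Finally, a form $\nu\ge0$ on $C$ which cuts out $F\in\mathcal K$ extends by $\nu(o_j):=\nu(w)/h>0$, and so (i) is preserved.\hfill$\square$\medskip

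From now on $\Lambda:=\Lambda_1\oplus\Z^2$, with projection $\pi$ onto $\Lambda_1$. For a positive integer $K$ we define
\begin{equation}\label{DEFP}
P:=\conv\Bigl(\{\text{all clocks and bars}\}\cup\bigl\{\,o+KN\psi(o)(\pm b_1\pm b_2)\bigm| o\in O\,\bigr\}\Bigr),
\end{equation}
where the two signs are chosen independently. This polytope spans $\Lambda\otimes\R$.

\begin{proposition}\label{GLUE}
There is a $K$, depending only on the shape of the formula, such that the following holds.

\noindent\emph{(i)} The polytope $P$ has a basic triangulation if and only if the pieces have compatible basic triangulations.

\noindent\emph{(ii)} In any case, $P$ is covered by basic simplices of full dimension.
\end{proposition}

\noindent\textit{Proof}. For $F\in\mathcal K$, let $G_F$ be the convex hull of the parts of clocks and bars lying over $F$. It is a face of a piece. By Lemma \ref{SEP}(i) it equals $P\cap\pi^{-1}(F)$ and is a face of $P$. In particular the pieces are faces of $P$, which proves the ``only if'' part of (i).

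Each $G_F$ is tame. Indeed, let $\xi\le0$ on $G_F$. Subtract a large multiple of $\nu\circ\pi$, where $\nu\ge0$ cuts out $F$ in $C_1$. The new form is non-positive on every piece, with the same zero set and the same vertical part, and Lemma \ref{ISTAME} applies.\smallskip

\emph{Decomposition of $P$.} For a maximal cone $\sigma=F+\pos(O_\sigma)$ of $\Sigma$, let $P_\sigma$ be the convex hull of those generators in (\ref{DEFP}) which lie over $\sigma$. We claim that
\begin{equation}\label{CELLS}
P\cap\pi^{-1}(\sigma)=P_\sigma
\end{equation}
if $K$ is large. Let $\eta$ be a linear form on $\R^2$ with $|\eta(b_1)|+|\eta(b_2)|=1$. For $v\in A_0\cup O$, let $h_\eta(v)$ be the maximum of $\eta$ on the vertical parts of the generators over $v$. Then $|h_\eta(v)-KN\psi(v)|\le N$. By Lemma \ref{SEP}(iii), the upper regular subdivision defined by $h_\eta$ refines $\Sigma$ as soon as $K$ exceeds a constant which depends only on $\Sigma$ and $\psi$. Then, over each point of $\sigma$, the maximum of $\eta$ on the fibre of $P$ is attained on the fibre of $P_\sigma$. The two fibres thus have the same support function, and (\ref{CELLS}) follows.\smallskip

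\emph{Two prisms.} Extend $\psi$ to a function on $C_1$ which is linear on each cone of $\Sigma$. On each maximal cone it is given by an integral linear form, by Lemmas \ref{TU}(i) and \ref{SEP}(ii). Put $\varphi:=2KN\,\psi\circ\pi$, and define
\[
X^0_\sigma:=\conv(G_F\cup O_\sigma),\qquad
X^k_\sigma:=\{\,y+tb_k\mid y\in X^{k-1}_\sigma,\ 0\le t\le\varphi(y)\,\}\quad(k=1,2).
\]
Let $X^k:=\bigcup_\sigma X^k_\sigma$, so that $X^k\cap\pi^{-1}(\sigma)=X^k_\sigma$. The map $y\mapsto y-\frac12\varphi(y)(b_1+b_2)$ agrees over each $\sigma$ with an automorphism of $\Lambda$, and it carries $X^2_\sigma$ onto $P_\sigma$. By (\ref{CELLS}) it suffices to find a basic triangulation of $X^2$ which restricts to a triangulation of each $X^2_\sigma$.

Suppose that compatible basic triangulations of the pieces are given. The joins of the simplices in $G_F$ with the sets $O_\sigma$ triangulate $X^0$, and they are basic by Lemma \ref{SEP}(ii). Now assume that $X^{k-1}$ has a basic triangulation which restricts to each $X^{k-1}_\sigma$. Its \emph{upper boundary} is the set of points $y$ such that $y+tb_k\notin X^{k-1}$ for all $t>0$. Over $\sigma$ this is the union of the faces
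\[
Z=X^{k-1}_\sigma\cap\ker\xi,\qquad\text{where }\xi\le0\text{ on }X^{k-1}_\sigma\text{ and }\xi(b_k)>0 .
\]
In particular it is a subcomplex.

We claim that $\Lambda_Z+\Z b_k$ is saturated for each such face $Z$. The vertices of $Z$ lie over points of $(A_0\cap F)\cup O_\sigma$. By Lemmas \ref{TU}(i) and \ref{SEP}(ii), $\pi(\Lambda_Z)$ is saturated. It therefore suffices to show that $(\Lambda_Z\cap\Z^2)+\Z b_k$ is saturated in $\Z^2$. This is clear if $\Lambda_Z\cap\Z^2=0$. Otherwise $\Lambda_Z\cap\Z^2=\ker\xi\cap\Z^2$, and we must show that $\xi(\Z^2)=\Z\,\xi(b_k)$. That is obvious if $k=2$ and $\xi(b_1)=0$. In the remaining cases $Z$ has at most one point over each $o\in O_\sigma$. As $O_\sigma$ is linearly independent modulo $\lin(F)$, every vertical vector of $\lin(Z)$ then lies in $\lin(Z\cap G_F)$. The claim follows from the tameness of $G_F$.

Hence, for every simplex $\tau$ of the upper boundary, the vertices of $\tau$ together with $b_k$ form a basic set. The prism
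\[
\{\,y+tb_k\mid y\in\tau,\ 0\le t\le\varphi(y)\,\}
\]
is thus lattice equivalent to a polytope $G(J)$, with one clock of length $\varphi(v)\ge0$ for each vertex $v$ of $\tau$. Fix a total order on the vertices of the upper boundary. Triangulate each prism by the word in which its clocks complete all their ticks one after another, in this order. These triangulations are basic and agree on common faces. The prisms meet $X^{k-1}$ only in their bases, they meet each other in the prisms over common faces, and together with $X^{k-1}$ they fill $X^k$. So $X^k$ has a basic triangulation which restricts to each $X^k_\sigma$. Taking $k=1,2$ proves (i).

Finally, each single piece has a basic triangulation, by Lemma \ref{WORDS} and Prop.~\ref{EXIST}. The same construction, applied to one cone $\sigma$, shows that each $P_\sigma$ has a basic triangulation. By (\ref{CELLS}) this proves (ii).\hfill$\square$\bigskip

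\noindent\textbf{Proof of Theorem \ref{MAIN}}: The equivalence of (iii) and (iv) is the theorem of Jones and Selman, and (ii)$\Rightarrow$(i) is trivial.

Assume (i). The dimension of $P_n$ is constant and its coordinates are polynomials in $n$, so its normalized volume is bounded by a polynomial in $n$. A basic triangulation has exactly this number of maximal simplices. We can guess such a list, and check in time polynomial in $n$ that the simplices are basic, lie in $P_n$, meet in common faces, and have the right total volume. By \S1\textsf{(b)} this proves (iii).

Assume (iii). Take the formulas $\mathcal F_n$ of Lemma \ref{MACHINE}, and let $P_n$ be the polytope (\ref{DEFP}) of $\mathcal F_n$. The data $\Lambda$, $O$, $\psi$ and $K$ depend only on the shape, which is the same for all $L$ and $n$. So the rank $d_0$ of $\Lambda$ and the number $v_0$ of generating points in (\ref{DEFP}) are absolute constants. These points are integral affine functions of the parameters of $\mathcal F_n$, hence integer polynomials in $n$. Choosing coordinates on $\Lambda$ with the height as first coordinate, we obtain a polynomial series. By Propositions \ref{SAT} and \ref{GLUE}, every $P_n$ is covered by basic simplices of full dimension, and $P_n$ has a basic triangulation if and only if $n\in L$. This proves (ii).\hfill$\square$\bigskip

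\noindent\textbf{Proof of Corollary \ref{KOR}}: (i) In fixed dimension the volume of $P$ is at most exponential in the size of the input. So the procedure above places the problem in $\mathsf{NEXP}$. Choose an $\mathsf{NEXP}$-complete set $L\in\mathsf{NE}$, and a series for $L$ as in Thm.~\ref{MAIN}(ii). The vertices of $P_n$ can be computed in time polynomial in the number of digits of $n$. This proves hardness for $d=d_0$. For $d>d_0$ use $P_n\times[0,1]^{d-d_0}$. It has $P_n$ as a face, and a basic triangulation or cover of $P_n$ extends to it by the prism triangulations used above. If the problem were in $\mathsf{NP}$, then $\mathsf{NEXP}=\mathsf{NP}$. If it were in $\mathsf{coNP}$, then $\mathsf{NP}\subseteq\mathsf{NEXP}\subseteq\mathsf{coNP}$, so that $\mathsf{NP}=\mathsf{coNP}$ and again $\mathsf{NEXP}=\mathsf{NP}$. Both contradict \S1\textsf{(d)}.

(ii) For a Turing machine $M$, let $L_M$ be the set of those $n$ for which $M$, started on the empty tape, halts within $n$ steps. Both $L_M$ and its complement belong to $\mathsf{NE}$. For each of them, the index $\kappa$ and the polynomial $T$ in Lemma \ref{MACHINE} can be computed from $M$, and so can the resulting series. The first series has a resolvable member if and only if $M$ halts. All members of the second are resolvable if and only if $M$ does not halt.\hfill$\square$\bigskip

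\noindent\textbf{Comment and open problems}. The triangulations of the polytopes $P_\sigma$ always exist; what may fail is their compatibility. Geometrically, each $U_{P_n}$ has a crepant partial resolution all of whose affine toric charts admit crepant resolutions. So the obstruction in Theorem \ref{MAIN} is a global one. The prism construction, which makes all toric complete intersections resolvable, serves here to remove every obstruction except the prescribed one.

Three questions are left open. First, the words in Prop.~\ref{SAT} need not come from a common linear order of all ticks, and our triangulations need not be coherent. Is there an analogue of Theorem \ref{MAIN} for \emph{projective} crepant resolutions? The two existence problems already differ for cyclic quotient singularities of dimension four \cite{Burek}. Second, can the $P_n$ be chosen to be simplices? That would extend our results to abelian quotient singularities, the original setting of \cite{IR} and \cite{DHZ2}. Third, what is the smallest dimension in which a polynomial series can have a resolvable set that is not eventually periodic?

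\end{document}
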